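\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OmZ}{\Omega^1_Z}
\newcommand{\Ez}[2]{E_{#1,#2}T^*_Z}
\newcommand{\Sch}[1]{\Gamma^{#1}}
\DeclareMathOperator{\Sym}{Sym}
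\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\md}{md}

\title[The range of validity of the Diverio--Trapani conjecture]{The range of validity of\\ the Diverio--Trapani conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Invariant jet differentials, ample vector bundles, complete intersections, Schur powers, iterated integrals, Diverio--Trapani conjecture}

\begin{document}

\begin{abstract}
We attach to each order $k$ and weight $m$ an integer $\rho(k,m)$, defined by linear algebra. We prove that the bundle $E_{k,m}T^*_Z$ of invariant jet differentials is ample on the intersection $Z\subset\PP^N$ of $c$ general hypersurfaces of degree $d\gg0$ if and only if $c\,\rho(k,m)\ge\dim Z$. We deduce that the Diverio--Trapani conjecture holds for all large weights exactly when $N\le3c$, and for some weight exactly when $N\le4c$. For instance, on a general threefold of large degree in $\PP^4$, the bundle $E_{3,m}T^*_Z$ is ample precisely when $m=7$, or $m\ge11$ and $m\equiv1,2,4\pmod5$.

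Raising the order does not repair the conjecture for large weights: if $N>120c$, then for every $k$ and every smooth $Z$ only finitely many of the bundles $E_{k,m}T^*_Z$ are nef.
\end{abstract}

\maketitle

\section{Genesis}

This note grew out of the first case left undecided in \cite{Div26}, that of order $3$ and weight $6$ on a threefold in $\PP^4$. The top symbol there gives the canonical bundle, which is no obstruction to ampleness. However, no change of coordinates produces the square of the second-order Wronskian out of the third-order one. That square therefore survives in another quotient, and this quotient is an obstruction.

At weight $7$ the same calculation leaves nothing over. One is led to ask whether a jet bundle with no bad quotient is in fact ample. It is, and this turns the conjecture of Diverio and Trapani into a problem of invariant theory.

\subsection*{Who did what}
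The idea of playing a quotient of $E_{k,m}T^*_Z$ against the Br\"uckmann--Rackwitz theorem comes from \cite{Div26}, where it is credited to ChatGPT-6 Astra and developed by Diverio. Our proof of ampleness follows the method of Brotbek and Darondeau. Further debts are listed in \S\ref{sec:new}.

\section{Statement, conventions, and the conjecture}

\subsection{Conventions}
We work over $\CC$. Ampleness and nefness of vector bundles are as in \cite[Ch.~6]{Laz04}; both pass to quotients. We write $\Sch\lambda$ for the Schur functor of a partition $\lambda$, whose nonzero parts are its \emph{rows}, and we put $\tau_r(\lambda)=\sum_{i>r}\lambda_i$. For $k,m\ge1$, the bundle $\Ez km$ is Demailly's bundle of invariant jet differentials of order $k$ and weight $m$ \cite{Dem97}.

Throughout, $Z\subset\PP^N$ is a smooth complete intersection of codimension $c\ge1$ and dimension $n=N-c\ge1$. We call $Z$ \emph{general of degree $d$} if its equations lie in a suitable dense Zariski open set of $c$-tuples of forms of degree $d$. Our positive results concern such $Z$, as does \cite[Thm.~C]{Deng20}. Our negative results hold for every $Z$, of any multidegree.

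\subsection{The conjecture}
\begin{conjecture}[{\cite[\S4]{DT10}, \cite[Conj.~0.4]{Deng20}}]\label{conj}
If $k\ge N/c-1$ and $Z$ is general of sufficiently high degree, then $\Ez km$ is ample.
\end{conjecture}

As in \cite{Div26}, we consider three quantifiers on the weight:
\begin{enumerate}
\item[(A)] for all large $m$, which is Deng's formulation;
\item[(A$'$)] for all large multiples $m$ of some integer;
\item[(B)] for at least one $m$.
\end{enumerate}
We say that a reading \emph{holds for $(N,c)$} if it holds for every $k\ge N/c-1$. The least such order, $\lceil n/c\rceil$, is the \emph{threshold}.

\subsection{Perspective: what was known}
The case $k=1$ is Debarre's conjecture, proved by Brotbek--Darondeau \cite{BD18} and Xie \cite{Xie18}. Etesse \cite{Ete21} extended it to Schur powers of $\OmZ$ with at least $n/c$ rows. In higher order, Brotbek \cite{Bro17} and Deng \cite{Deng20} obtained positivity away from the singular jets, and Deng found an ample subbundle of $\Ez km$ for suitable $m$.

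In the other direction, \cite{Div26} shows that $\Ez3m$ is not ample if $N>3c$ and $5\mid m$ or $m=8$. It also shows that $\Ez4m$ is not ample if $N>4c$, $m\ge7$ and $m\equiv0,1,2\pmod7$. This refutes (A) and (A$'$) for $3c<N\le5c$. Reading (B), the order $2$ and the orders $k\ge5$ are left open there.

\subsection{Main results}
Put
\[
\cM=\{7\}\cup\{m\ge11:\ m\equiv1,2,4\pmod5\}.
\]

\begin{theorem}\label{thm:main}\leavevmode
\begin{enumerate}
\item Let $N\le3c$ and $k\ge2$. If $Z$ is general of degree $d\ge d_0(N,k)$, then $\Ez km$ is ample for all $m\ge3$.
\item Let $3c<N\le4c$. If $m\in\cM$, then $\Ez3m$ is ample for $Z$ general of degree $d\ge d_0(N,m)$. If $m\notin\cM$, it is not nef on any $Z$. For $k\ge4$ and $Z$ general of degree $d\ge d_0(N,k)$, the bundle $\Ez k{12}$ is ample if $k\ne5$, and $\Ez k{13}$ is ample if $k=5$.
\item Let $N>4c$ and let $k$ be the threshold. Then $\Ez km$ is not nef, for any $m$ and any $Z$.
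\end{enumerate}
\end{theorem}

Together with the known case $k=1$, this decides the conjecture.

\begin{corollary}
Readings \textup{(A)} and \textup{(A$'$)} of Conjecture~\ref{conj} hold for $(N,c)$ if and only if $N\le3c$. Reading \textup{(B)} holds for $(N,c)$ if and only if $N\le4c$.
\end{corollary}

Behind these statements is an integer $\rho(k,m)\in[1,k]$, the \emph{row number} of Definition~\ref{def:rho}. It depends neither on $N$ nor on $c$.

\begin{theorem}[Ampleness criterion]\label{thm:criterion}
If $c\,\rho(k,m)<n$, then $\Ez km$ is not nef on any $Z$. If $c\,\rho(k,m)\ge n$, then it is ample for $Z$ general of degree $d\ge d_0(N,k,m)$.
\end{theorem}

\begin{theorem}\label{thm:rho}\leavevmode
\begin{enumerate}
\item $\rho(k,m)\ge2$ for $k\ge2$ and $m\ge3$.
\item $\rho(3,m)=3$ if and only if $m\in\cM$.
\item $\rho(k,12)\ge3$ for $k=4$ and for $k\ge6$, and $\rho(5,13)\ge3$.
\item $\rho(k,m)\le k-1$ for all $k\ge4$ and all $m$.
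\item Put $l_0=k\ge2$ and $l_{s+1}=4\lceil\log_2l_s\rceil$. Then $\rho(k,m)<2^s(l_s+1)$ for all $s\ge0$ and all $m$.
\end{enumerate}
\end{theorem}

By (5), the order needed to make even one bundle $\Ez km$ nef grows faster than any fixed iterate of the exponential of $n/c$, whereas the conjecture predicts linear growth. For large weights no order suffices.

\begin{theorem}\label{thm:large}
Assume $N>120c$. For every $k$ and every $Z$, the bundle $\Ez km$ is nef for only finitely many $m$. For $k=3$ the same holds as soon as $N>3c$.
\end{theorem}

\subsection{Organisation}
Section~\ref{sec:rho} defines the row number. The two halves of Theorem~\ref{thm:criterion} are proved in Sections~\ref{sec:vanishing} and~\ref{sec:ample}. Sections~\ref{sec:low} and~\ref{sec:twelve} contain parts (1)--(3) of Theorem~\ref{thm:rho}. Section~\ref{sec:four} contains parts (4) and (5), and completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:large} proves Theorem~\ref{thm:large}, and Section~\ref{sec:remarks} says what remains open.

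\subsection{What is new and what is not}\label{sec:new}
The vanishing statement of Section~\ref{sec:vanishing} is of a known kind \cite{BR90,Bro16}; we include its short proof. The Fermat-type equations and the map to an incidence variety in Section~\ref{sec:ample} are those of \cite{BD18,Bro17,Deng20,Ete21}. Deng already viewed Wronskians as morphisms from an exterior power of a bundle of jets. The generators in order three are taken from \cite{Rou06}, and iterated integrals from Chen \cite{Che77}.

To our knowledge the following are new: the presentation of the whole of $\Ez km$ as a quotient of Schur powers of the bundle of jets of functions; the ampleness of these powers; and the use of iterated integrals and of a dimension count to find quotients with few rows. These last two arguments need no generators of the invariant algebra, which is why they work in every order.

\section{The row number of a jet bundle}\label{sec:rho}

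Let $R=t\,\CC[t]/(t^{k+1})$, and let $U$ be the unipotent group of reparametrisations $\varphi=t+\varphi_2t^2+\dots+\varphi_kt^k$. A $k$-jet of a curve through $0\in\CC^p$ is a tuple $x=(x_1,\dots,x_p)\in R^p$. Let $E_{k,m}(p)$ be the space of $U$-invariant polynomials on $R^p$ of weight $m$, where $x_i^{(j)}$ has weight $j$. It is the fibre of the invariant jet bundle in dimension $p$. The word \emph{degree} will mean the ordinary degree of a polynomial.

An invariant has \emph{type} $\lambda$ if it lies in the $\lambda$-isotypic component for $\GL_p$. By Cauchy's formula, the types which occur have at most $k$ rows and satisfy $m/k\le|\lambda|\le m$. The same formula gives:
\begin{enumerate}
\item[(C)] an invariant involves only types with at least $r$ rows if and only if it vanishes on all tuples spanning a subspace of $R$ of dimension $<r$.
\end{enumerate}

A polynomial map $g\colon(\CC^p,0)\to(\CC^{p'},0)$ induces a pull-back $g^*\colon E_{k,m}(p')\to E_{k,m}(p)$, by $g^*Q(x)=Q(g(x))$. Linear maps preserve types; non-linear maps do not. For a set $\cT$ of partitions, let
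\[
I_\cT(p)\subset E_{k,m}(p)
\]
be the span of all $g^*Q$, where $p'$ and $g$ are arbitrary and $Q$ has type in $\cT$. These spaces are stable under pull-backs. We write $I_r(p)$ when $\cT$ consists of the partitions with at least $r$ rows.

\begin{definition}\label{def:rho}
The \emph{row number} $\rho(k,m)$ is the largest $r$ such that $I_r(p)=E_{k,m}(p)$ for all $p$.
\end{definition}

A highest weight vector with fewer than $r$ rows involves only $x_1,\dots,x_{r-1}$. Hence, for $r\ge2$,
\begin{equation}\label{eq:test}
\rho(k,m)\ge r\iff I_r(r-1)=E_{k,m}(r-1).
\end{equation}

For a smooth variety $X$, let $J_X$ be the vector bundle with fibres $\mathfrak m_z/\mathfrak m_z^{k+1}$.

\begin{proposition}\label{prop:dichotomy}
Let $X$ be smooth of dimension $n$.
\begin{enumerate}
\item If $I_\cT(p)\ne E_{k,m}(p)$ for some $p\le n$, then $E_{k,m}T^*_X$ has a nonzero quotient $\Sch\lambda\Omega^1_X$ with $\lambda\notin\cT$ and $|\lambda|\ge m/k$.
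\item If $I_\cT(n)=E_{k,m}(n)$, then $E_{k,m}T^*_X$ is a quotient of a finite direct sum of bundles $\Sch\lambda J_X$ with $\lambda\in\cT$ and $|\lambda|\le m$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Restriction maps $E_{k,m}(n)$ onto $E_{k,m}(p)$ and $I_\cT(n)$ into $I_\cT(p)$. So $\bar E=E_{k,m}(n)/I_\cT(n)$ is nonzero. It is graded by the degree, changes of coordinates act on it, and it contains no type from $\cT$. Let $e$ be its lowest degree. For $P$ homogeneous, all terms of $g^*P-(dg_0)^*P$ have degree greater than $\deg P$. Thus $\bar E_{>e}$ is stable, and a change of coordinates acts on $\bar E/\bar E_{>e}$ through its Jacobian matrix. The corresponding quotient bundle is a direct sum of Schur powers of $\Omega^1_X$, and any summand will do.

(2) Let $Q\in E_{k,m}(p')$ have type $\lambda$. A tuple $g\in J_{X,z}^{\,p'}$ defines the invariant jet differential $f\mapsto Q(g\circ f)$ at $z$. This construction is intrinsic and homogeneous of degree $|\lambda|$ in $g$. It therefore gives a morphism
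\[
\Sym^{|\lambda|}(J_X\otimes\CC^{p'})=\bigoplus_{|\nu|=|\lambda|}\Sch\nu J_X\otimes\Sch\nu\CC^{p'}\longrightarrow E_{k,m}T^*_X .
\]
Since $(hg)^*Q=g^*h^*Q$ for $h\in\GL_{p'}$, it vanishes on the summands with $\nu\ne\lambda$. In local coordinates its image contains every $g^*Q$. By hypothesis, finitely many such morphisms are jointly surjective.
\end{proof}

\section{Vanishing}\label{sec:vanishing}

We need the Br\"uckmann--Rackwitz obstruction in a form which tolerates some short extra rows.

\begin{lemma}\label{lem:vanishing}
Assume $rc<n$. There is an integer $b=b(Z)$ such that a nonzero bundle $\Sch\lambda\OmZ$ is not nef whenever $|\lambda|>b\,\tau_r(\lambda)$.
\end{lemma}

\begin{proof}
Let $\widetilde\Omega$ be the cokernel of the Jacobian map $\bigoplus_{i=1}^c\cO_Z(-d_i)\to\cO_Z(-1)^{N+1}$. It contains $\OmZ$, by the Euler sequence. The Koszul complex resolves $\Sym^\ell\widetilde\Omega$, in length at most $c$, by sums of line bundles $\cO_Z(j)$ with $j\le-\ell$. A tensor product of $r$ such resolutions has length at most $rc<n$, and $H^i(Z,\cO_Z(j))=0$ for $j<0$ and $i<n$. Hence
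\[
H^0\big(Z,\Sym^{\ell_1}\OmZ\otimes\dots\otimes\Sym^{\ell_r}\OmZ\otimes\cO_Z(a)\big)=0\qquad\text{if }a<\textstyle\sum\ell_i.
\]
Choose $b\ge1$ so that $\OmZ$ embeds in a sum of copies of $\cO_Z(b-1)$. As $\Sch\mu\subset\bigotimes_i\Sym^{\mu_i}$, the bundle $\Sch\mu\OmZ\otimes\cO_Z(a)$ has no nonzero section when $a<|\mu|-b\,\tau_r(\mu)$.

If $\Sch\lambda\OmZ$ is nef, then $\Sym^2(\Sch\lambda\OmZ)\otimes\cO_Z(1)$ is ample. For $a\gg0$ its $a$-th symmetric power is globally generated, and so is the nonzero quotient $\Sch{2a\lambda}\OmZ\otimes\cO_Z(a)$. Thus $a\ge2a(|\lambda|-b\,\tau_r(\lambda))$, which forces $|\lambda|\le b\,\tau_r(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}, first half]
Let $r=\rho(k,m)$ and assume $rc<n$. By \eqref{eq:test}, $I_{r+1}(r)\ne E_{k,m}(r)$. Proposition~\ref{prop:dichotomy}(1) gives a nonzero quotient $\Sch\lambda\OmZ$ with $\tau_r(\lambda)=0<|\lambda|$, and Lemma~\ref{lem:vanishing} applies.
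\end{proof}

\section{Ampleness on general complete intersections}\label{sec:ample}

In this section $r=\lceil n/c\rceil$, so that $c(r+1)\ge N$.

\begin{theorem}\label{thm:wedge}
Let $a\ge1$. If $Z$ is general of degree $d\ge d_0(N,k,a)$, then $\Lambda^r(J_Z(-a))$ is ample.
\end{theorem}

\begin{proof}
Write $J=J_{\PP^N}$. Let $\bG\to\PP^N$ be the Grassmann bundle of $r$-dimensional subspaces $S\subset J_x^\vee$, and let $\cL=\det S^\vee$. Adding the evaluation at $x$ to $S$ gives an $(r+1)$-dimensional space $\hat S$ of linear forms on $\cO_x/\mathfrak m_x^{k+1}=\CC\oplus J_x$.

For any forms $F=(F_1,\dots,F_c)$ of degree $d$, let $\bG_F$ be the set of $(x,S)$ such that $\hat S$ kills the ideal generated by the $F_i$. The $\bG_F$ are the fibres of a proper family over the space of all $F$. If $F$ defines a smooth $Z$, then $\bG_F$ is the Grassmann bundle of rank $r$ quotients of $J_Z$.

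By a theorem of Laytimi and Nahm \cite[Cor.~1.2]{LN19}, $\Lambda^rE$ is ample if and only if the determinant of the universal rank $r$ quotient of $E$ is ample. Ampleness is Zariski open in proper families \cite[Thm.~1.2.17]{Laz04}. So it suffices to find one $F$ such that $\cL(-ra)$ is ample on $\bG_F$.

\emph{Step 1: the model.}
Fix $\delta=\dim\bG+r$. Let $\Sigma\subset\{0,\dots,N\}$ have $s+1\ge2$ elements, and let $V_\Sigma$ be the space of forms of degree $\delta$ on the projective space $\PP^s$ with coordinates $(z_j)_{j\in\Sigma}$. Call an element of $(V_\Sigma^{r+1})^c$ \emph{good} if each of its $c$ blocks is linearly independent and its $c(r+1)$ forms have finitely many common zeros.

The elements which are not good have codimension greater than $\dim\bG$. Indeed, dependence of a block has codimension at least $\delta+1-r$. If the first $s$ forms have infinitely many common zeros, then one of them vanishes on a positive-dimensional component of the zero set of the preceding ones. This imposes at least $\delta+1$ linear conditions on it.

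Let $\GG=\operatorname{Grass}(r+1,V_\Sigma)^c$, with the product $\cO_\GG(1)$ of the Pl\"ucker bundles. Let $Y\subset\GG\times\PP^s$ be the variety of common zeros, with projection $\pi\colon Y\to\GG$. Choose $\kappa\ge1$ such that $\pi_*(\cO_{\PP^s}(-1)|_Y)\otimes\cO_\GG(\kappa)$ is globally generated, for every $\Sigma$. The map $\pi$ is finite over the open set where its fibres are finite. Hence
\begin{equation}\label{eq:model}
\big(\cO_\GG(\kappa)\boxtimes\cO_{\PP^s}(-1)\big)|_Y\ \text{ has no base point on the finite fibres of }\pi .
\end{equation}
Neither $\delta$ nor $\kappa$ depends on $d$.

\emph{Step 2: the equations.}
For $d$ large, write $d=\eps+q\delta$ with $k\le\eps<k+\delta$ and $q>k$. Take
\[
F_i=\sum_{|I|=\delta}A_{i,I}(X)\,X^{qI},\qquad\deg A_{i,I}=\eps .
\]
Given $\Sigma$, fix $j_0\in\Sigma$. For $I$ supported in $\Sigma$ put
\[
\mu_I=(X^I/X_{j_0}^\delta)^q,\qquad\theta_{i,I}=\mu_I^{-1}\,j^k\big(\mu_IA_{i,I}/X_{j_0}^\eps\big).
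\]
Here $j^k$ denotes the $k$-jet, so $\theta_{i,I}$ is a rational section of $\cO\oplus J$. By the Leibniz rule its poles lie on the coordinate hyperplanes and have order at most $\eps+k$, whatever $q$ is. It is thus a section of $(\cO\oplus J)(e)$, with $e=(N+1)(2k+\delta)$.

Let $(x,S)\in\bG$ with $X_j(x)\ne0$ for all $j\in\Sigma$, and let $D_0,\dots,D_r$ be a basis of $\hat S$. Consider the forms
\begin{equation}\label{eq:forms}
\sum_I\langle D_l,\theta_{i,I}(x)\rangle\,z^I\in V_\Sigma\qquad(1\le i\le c,\ 0\le l\le r).
\end{equation}
Since $\eps\ge k$ and $\mu_I$ is a unit at $x$, the linear map from the coefficients $(A_{i,I})$ to the tuple \eqref{eq:forms} is onto $(V_\Sigma^{r+1})^c$. By Step~1 and a dimension count, for general coefficients the tuple \eqref{eq:forms} is good for all $\Sigma$ and all such $(x,S)$. We fix such coefficients.

\emph{Step 3: degrees on curves.}
Let $C$ be a smooth projective curve mapping to $\bG_F$, and let $h=\deg_C\cO(1)$. We claim that
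\begin{equation}\label{eq:height}
qh\le\kappa c\,\big(\deg_C\cL+(r+1)eh\big).
\end{equation}
This is clear if $h=0$. Otherwise let $\Sigma$ be the set of $j$ such that $X_j$ does not vanish identically on $C$; it has at least two elements. The spans of the blocks of \eqref{eq:forms} define a morphism $C\to\GG$. The Pl\"ucker coordinates of each block are sections of $\cL((r+1)e)$ on $C$, so
\[
\deg_C\cO_\GG(1)\le c\,(\deg_C\cL+(r+1)eh).
\]
At a general point of $C$, the terms of $F_i$ with $I$ not supported in $\Sigma$ vanish to order at least $q>k$. Therefore
\[
\sum_I\langle D_l,\theta_{i,I}(x)\rangle\,\mu_I(x)=\langle D_l,j^k(F_i/X_{j_0}^d)\rangle=0 .
\]
So the morphism $[X_j^q]_{j\in\Sigma}\colon C\to\PP^s$, which has degree $qh$, lifts $C\to\GG$ to $Y$. A general point of $C$ lands in a finite fibre of $\pi$, and \eqref{eq:model} gives \eqref{eq:height}.

\emph{Step 4: conclusion.}
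Fix $b$ such that $\cL(b)$ is ample on $\bG$. If $d$ is large then so is $q$, and $\cL(-2ra-b)$ is nef on $\bG_F$ by \eqref{eq:height}. Hence $\cL(-ra)^{\otimes2}$ is ample on $\bG_F$.
\end{proof}

\begin{corollary}\label{cor:schur}
Let $\eta>0$. If $Z$ is general of degree $d\ge d_0(N,k,\eta)$, then all the nonzero bundles $\Sch\lambda J_Z$ with $\lambda_r\ge\eta|\lambda|>0$ are ample.
\end{corollary}

\begin{proof}
Choose $b\ge1$ such that $J_{\PP^N}(b)$, and hence its quotient $J_Z(b)$, is globally generated. Apply Theorem~\ref{thm:wedge} with $a\ge b/\eta$. Then
\[
(\Lambda^rJ_Z)^{\otimes\lambda_r}\otimes J_Z^{\otimes(|\lambda|-r\lambda_r)}
\]
is the tensor product of an ample bundle and a globally generated one. It is therefore ample, and $\Sch\lambda J_Z$ is a direct summand of it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}, second half]
Here $\rho(k,m)\ge r$. Combine Proposition~\ref{prop:dichotomy}(2) with Corollary~\ref{cor:schur} for $\eta=1/m$.
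\end{proof}

\section{Two rows, and order three}\label{sec:low}

\subsection{Two rows, uniformly in the weight}
Write $W(x,y)=x'y''-y'x''$.

\begin{proposition}\label{prop:two}
Let $k\ge2$, $m\ge3$ and $\cT=\{\lambda:\lambda_2\ge m/(4k^2)\}$. Then $I_\cT(p)=E_{k,m}(p)$ for all $p$.
\end{proposition}

\begin{proof}
It suffices to treat a highest weight vector $P$, of type $\lambda$ say. Let $\tau=\tau_1(\lambda)$. If $\tau\ge m/(4k)$ then $\lambda\in\cT$, so assume $\tau<m/(4k)$.

Using $x_1$ as parameter, we can write $P$ as $(x_1')^m$ times a polynomial of degree $\tau$ in the $d^jx_i/dx_1^j$, with $i\ge2$ and $j\le k$. These have denominators $(x_1')^{2j-1}$. So $P$ is divisible by $(x_1')^{m-(2k-1)\tau}$. This exponent exceeds $m/2$, and it equals $m$ when $m\le5$. Thus $P=(x_1')^{3j}P'$, with $P'$ invariant and $j=\max(1,\lfloor m/6\rfloor)\ge m/16$.

Now $W(x_1,x_1^2)=2(x_1')^3$. Hence $P$ is the pull-back of $2^{-j}W(x_1,z)^jP'$ under $z=x_1^2$. By the Littlewood--Richardson rule, every type in this product contains $(j,j)$, and so lies in $\cT$.
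\end{proof}

This proves Theorem~\ref{thm:rho}(1). If $N\le3c$ then $\lceil n/c\rceil\le2$, so Theorem~\ref{thm:main}(1) follows from Proposition~\ref{prop:dichotomy}(2) and Corollary~\ref{cor:schur} with $\eta=1/(4k^2)$.

\subsection{Order three}
\begin{proof}[Proof of Theorem~\ref{thm:rho}\textup{(2)}]
By \cite[Th\'eor\`eme~3.2]{Rou06}, the algebra $\bigoplus_mE_{3,m}(2)$ is generated by
\[
v_i=x_i',\qquad W=W(x_1,x_2),\qquad A_i=x_i'(x_1'x_2'''-x_2'x_1''')-3x_i''W\qquad(i=1,2).
\]
Their weights are $1,3,5$, their degrees are $1,2,3$, and $v_2A_1-v_1A_2=3W^2$.

Let $D$ be the third-order Wronskian of three functions. A highest weight vector with three rows is divisible by $D$, and any multiple of $D$ has only types with three rows. So the spaces $I_3(2)$, for varying $m$, form the ideal $\mathfrak a$ generated by the $D(g_1,g_2,g_3)$, where the $g_i$ are nonconstant monomials in $x_1,x_2$. These have weight $6$ and degree at least $4$. Those of degree $4$ are, up to sign,
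\[
D(x_1,x_2,x_ix_j)=-(v_iA_j+v_jA_i).
\]
Moreover $D(x_1,x_2,x_1^3)=6v_1^3W$ and $D(x_1,x_1^2,x_1^3)=12v_1^6$. All three identities are checked by taking $x_1=t$.

Modulo $\mathfrak a$ we have $v_1A_1=v_2A_2=0$ and $v_2A_1=-v_1A_2=\frac32W^2$. It follows that $v_iW^2=A_iW^2=W^4=0$. Write $v^j$ and $A^q$ for arbitrary monomials of degrees $j$ and $q$ in the $v_i$ and the $A_i$. Since $\mathfrak a$ is $\GL_2$-stable, the quotient is spanned by
\[
A^q,\quad WA^q\quad(q\ge0),\qquad v^j\ (j\le5),\qquad v^jW\ (j\le2),\qquad W^2,\quad W^3 .
\]
None of these has weight in $\cM$. By \eqref{eq:test}, $\rho(3,m)=3$ for $m\in\cM$.

Conversely, $\mathfrak a$ is zero in weights $\le5$. Grade the algebra by $5\deg-3\operatorname{wt}$. This takes the values $2,1,0$ on $v_i,W,A_i$, the value $2$ on the generators of $\mathfrak a$ of degree $4$, and values $\ge7$ on its other generators. So $A_1^q$ and $WA_1^q$ are not in $\mathfrak a$, which settles $m\equiv0,3\pmod5$. For $e=0,1$, the part of $\mathfrak a$ with the weight and degree of $W^{2+e}$ is spanned by the $W^e(v_iA_j+v_jA_i)$. This is an irreducible $\mathrm{SL}_2$-module of dimension $3$, so it does not contain $W^{2+e}$. This settles $m=6$ and $m=9$.
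\end{proof}

\section{Three rows in every order}\label{sec:twelve}

We prove Theorem~\ref{thm:rho}(3) by a direct calculation. By \eqref{eq:test}, we must show that every highest weight vector of $E_{k,m}(2)$ lies in $I_3(2)$.

\subsection{Coordinates}
For $(x,y,z)\in R^3$ with $x'\ne0$, let $y_j,z_j$ be the Taylor coefficients of $y,z$ as functions of $x$. The invariants of weight $m$ are the $(x')^mP$, where $P$ is a polynomial in the $y_j,z_j$ $(1\le j\le k)$ whose pole along $x'=0$ has order at most $m$. We omit the factor $(x')^m$.

A general jet with $x'=0$ can be reparametrised so that $x=-t^2/4$. The order of the pole can therefore be read off along the curves $(-t^2/4,y(t),z(t))$ as $t\to0$. A term $t^a$ of $y(t)$ contributes $t^{a-2j}[\xi^j](1-4\xi)^{a/2}$ to $y_j$. So for $j\ge2$
\begin{equation}\label{eq:expansion}
t^{2j-1}y_j=\alpha_0u_j+\alpha_2u'_jt^2+\alpha_3\delta_{j2}t^3+\alpha_4u''_jt^4+\alpha_5(3\delta_{j2}-4\delta_{j3})t^5+O(t^6),
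\end{equation}
and likewise for $z_j$. The constants $\alpha_i$ are arbitrary, all $u_j$ are nonzero, $u'_j=3u_j/(2j-3)$, and
\[
\begin{array}{c|rrrrr}
j&2&3&4&5&6\\\hline
u_j&1&2&5&14&42\\
u'_j&3&2&3&6&14\\
u''_j&15&-10&-5&-6&-10
\end{array}
\]

The highest weight vectors of type $(m-w,b)$ in $E_{k,m}(2)$ are the polynomials in $y_2,\dots,y_k$ of degree $b$, with indices summing to $w$, whose pole has order at most $m$. Necessarily $2b\le w\le m-b$. A monomial has a pole of order $2w-b$. We say that a combination satisfies \emph{condition $i$} if its coefficient of $t^{b-2w+i}$ vanishes; condition $1$ always holds. Conditions $0$ and $2$ together exclude any nonzero combination of two monomials for which the sums $\sum3/(2j-3)$ over the factors differ.

The space $I_3(2)$ is stable under the infinitesimal substitution $x\mapsto x+\eps y$, which acts by
\[
f(P)=my_1P-\sum_j\frac{j+1}2\Big(\sum_{i=1}^jy_iy_{j+1-i}\Big)\frac{\partial P}{\partial y_j}.
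\]

\subsection{Invariants with three rows}
For $2\le i<j$ put $[i,j]=y_iz_j-y_jz_i$. By \eqref{eq:expansion} its pole has order at most $2(i+j)-4$. By (C), an invariant in the ideal of these brackets has only types with three rows. Consider
\begin{align*}
L&=6y_2[3,4]-y_3[2,4],\qquad G=3[3,6]-14[4,5],\\
T&=2y_2[2,6]-77y_2[3,5]+72y_3[2,5]-84y_4[2,4]+108y_3[3,4],\\
T_1&=y_2[3,5]-2y_3[3,4],\qquad T_2=25y_3[2,5]-28y_4[2,4]-15y_3[3,4].
\end{align*}
Substitute $u$ for the outer factors $y_j$. All five expressions then vanish when the brackets are evaluated on the pair $(u,u')$, and also on the pair $(u,\delta_{\bullet2})$. In addition, $T$ vanishes with outer factor $u$ and pair $(u,u'')$, and with outer factor $u'$ and pair $(u,u')$. By \eqref{eq:expansion}, the poles of $L,G,T$ have order at most $12$, and those of $T_1,T_2$ have order at most $13$.

We write $Q(g)$ for the pull-back of $Q$ under $z=g(x,y)$. Thus $z_j=\delta_{j2}$ for $g=x^2$, and $z_j=y_{j-1}$ for $g=xy$.

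\subsection{Weight twelve}
There is no highest weight vector with $b=2$ and $w=9$ or $10$. Indeed, condition $3$ removes $y_2y_7$ and $y_2y_8$, condition $5$ removes $y_3y_7$, and conditions $0$ and $2$ remove the two remaining monomials in each case. The highest weight vectors of order $\le3$ lie in $I_3(2)$, since $12\in\cM$. Modulo these, the others are combinations of
\begin{gather*}
y_4,\quad y_5,\quad y_6,\quad y_2y_4,\quad y_3y_4,\quad y_2y_5,\\
M=y_2(4y_2y_4-5y_3^2),\qquad S=y_2^2y_5-3y_2y_3y_4+2y_3^3,
\end{gather*}
and of the plane $\Pi\subset\langle y_2y_6,y_3y_5,y_4^2\rangle$ defined by condition $0$. For $k=4$ only $y_4$, $y_2y_4$, $y_3y_4$ and $M$ occur. We have
\begin{gather*}
[2,j](x^2)=-y_j,\qquad(y_2[2,4])(x^2)=-y_2y_4,\qquad L(x^2)=y_3y_4,\\
[3,5](xy)=y_3y_4-y_2y_5,\qquad3L(xy)-f(y_3y_4)=-4M .
\end{gather*}
This accounts for everything except $\Pi$ and $S$, without ever raising the order. Hence $\rho(4,12)\ge3$. If $k\ge6$, then $\Pi$ is spanned by
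\[
G(xy)=-3y_2y_6+17y_3y_5-14y_4^2,\qquad T(x^2)=-2y_2y_6-72y_3y_5+84y_4^2,
\]
and $G(y^2)-f(G(xy))=27S$. Hence $\rho(k,12)\ge3$.

\subsection{Order five, weight thirteen}
For $(b,w)=(3,10)$, conditions $0$ and $3$ remove $y_3^2y_4$, and then conditions $0$ and $2$ remove $y_2y_3y_5$ and $y_2y_4^2$. For $(b,w)=(2,9)$, $(2,10)$ and $(4,9)$ there is a single monomial, whose pole is too large. So the highest weight vectors are spanned by those of weight $12$ which do not involve $y_6$, together with one more for each of $(b,w)=(3,8)$ and $(3,9)$. It remains to reach these two, $S$, and $B=25y_3y_5-28y_4^2\in\Pi$. We have
\begin{gather*}
T_2(x^2)=-B,\qquad T_1(xy)=-S,\qquad(y_2[3,4])(xy)=y_2(y_3^2-y_2y_4),\\
3T_2(xy)+f(B)=-50y_2^2y_5+166y_2y_3y_4-120y_3^3 .
\end{gather*}
The last two are not proportional to $M$ and $S$ respectively. Hence $\rho(5,13)\ge3$.

This proves Theorem~\ref{thm:rho}(3). Theorem~\ref{thm:main}(2) now follows from Theorem~\ref{thm:criterion}, since $3c<N\le4c$ means $\lceil n/c\rceil=3$.

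\section{Order four and beyond}\label{sec:four}

Invariants can be pulled back by more than polynomial maps. The product
\[
u\prec v=\int_0^tu\,dv
\]
on $R$ commutes with reparametrisations, and $uv=u\prec v+v\prec u$. It makes $R$ a dual Leibniz, or Zinbiel, algebra in the sense of Loday \cite{Lod95}. A \emph{word} in $x_1,\dots,x_p$ is an iterated $\prec$-product of one or more of them. Words of length $>k$ vanish, and nonconstant monomials are sums of words. The bounds of this section come from the words which are not polynomials.

\subsection{Lattices}
Let $K=\CC((\eps))$ and $\mathfrak o=\CC[[\eps]]$.

\begin{lemma}\label{lem:lattice}
Let $x_1,\dots,x_p\in R\otimes K$, with some $x_i'\ne0$. Let $\Lambda$ be the $\mathfrak o$-module spanned by the words in the $x_i$. Suppose that the nonconstant monomials in the $x_i$ span a subspace of dimension $r$ of $\Lambda/\eps\Lambda$. Then $\rho(k,m)\le r$ for every $m$.
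\end{lemma}

\begin{proof}
Let $\nu$ be the least $\eps$-adic valuation of $P(x)$, for $P\in E_{k,m}(p)$. It is finite, because $(x_i')^m\ne0$. Let $w_1,\dots,w_s$ be words spanning $\Lambda$, and let $Q\in E_{k,m}(p')$. Then
\[
Q\Big(\sum_ja_{1j}w_j,\dots,\sum_ja_{p'j}w_j\Big)
\]
is a polynomial in the $a_{ij}$. Its coefficients are values at $x$ of elements of $E_{k,m}(p)$, since words commute with reparametrisations. So for $u\in\Lambda^{p'}$ we have $\eps^{-\nu}Q(u)\in\mathfrak o$, and the residue of this element depends only on $u$ modulo $\eps\Lambda$.

Let $u=g(x)$ with $g$ polynomial. Then $u$ is congruent to a tuple which spans a $K$-subspace of dimension at most $r$. If $Q$ has more than $r$ rows, the residue is therefore zero, by (C). Every element of $I_{r+1}(p)$ thus has valuation $>\nu$ at $x$, and $I_{r+1}(p)\ne E_{k,m}(p)$.
\end{proof}

\subsection{The threshold}
\begin{proof}[Proof of Theorem~\ref{thm:rho}\textup{(4)}]
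Take $x=\eps^2t$ and $y=\eps^3(t^2+t^3+t^4)$. The module $\Lambda$ is free of rank $k$. Since $k\ge4$, the linear form $\ell=[t^4]-[t^3]$ is defined on $R$. It kills $x$, $y$, $x^2$ and $xy$, and all other nonconstant monomials are divisible by $\eps^6$. On the other hand
\[
\ell(y\prec x)=\eps^5\big(\tfrac14-\tfrac13\big).
\]
So the monomials do not generate $\Lambda$. By Nakayama's lemma they do not span $\Lambda/\eps\Lambda$, and Lemma~\ref{lem:lattice} applies with $r\le k-1$.
\end{proof}

If $N>4c$, the threshold $k=\lceil n/c\rceil$ is at least $4$, and $c(k-1)<n$. So Theorem~\ref{thm:criterion} gives Theorem~\ref{thm:main}(3), and the proof of Theorem~\ref{thm:main} is complete.

\subsection{Iterated logarithms}
On an elliptic curve, words are exponentially more numerous than monomials. Write $R_l=t\,\CC[t]/(t^{l+1})$.

\begin{lemma}\label{lem:elliptic}
Let $l\ge2$ and $j=\lceil\log_2l\rceil$. There is $\eta\in R_l$ such that the $\mathfrak o$-span $\Lambda$ of the words in $X=\eps t$ and $Y=\eps^2\eta$ satisfies $X^{4j+1}\in\eps\Lambda$ and $Y^2\in\eps\Lambda$.
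\end{lemma}

\begin{proof}
On the affine curve $y^2=1-x^3$ consider $\omega_a=x^{a-1}y\,dx$, for $a=1,2$. Let $\zeta$ be a primitive cube root of unity. On the cycle lying over the broken line from $1$ through $0$ to $\zeta^i$, the period of $\omega_a$ is
\[
\pm2(\zeta^{ia}-1)\int_0^1x^{a-1}\sqrt{1-x^3}\,dx\qquad(i=1,2),
\]
with a sign depending only on the orientation. This matrix is invertible. Hence the iterated integrals of $\omega_1,\omega_2$ are linearly independent \cite{Che77}: a product of $s$ monodromy operators $\gamma-1$ kills those of length $<s$, and sends those of length $s$ to products of periods.

The span $H$ of the iterated integrals of length $\le j$, constants included, does not depend on the base point. It has dimension $2^{j+1}-1\ge l+1$. Choose a base point $(x_0,y_0)$ at which $t=x-x_0$ is a coordinate and the Wronskian of $H$ does not vanish. Then $H$ maps onto the space of $l$-jets.

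Put $\eta=y-y_0$, and give $t$ and $\eta$ the weights $1$ and $2$. Each integration of $\omega_a$ raises the weight by at most $4$, so the words of weight $\le4j$ span $R_l$. In particular their span contains $t^{4j+1}$, which gives the first assertion. The second holds because $\eta^2$ is a linear combination of $\eta,t,t^2,t^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rho}\textup{(5)}]
A \emph{degeneration} of a finite-dimensional algebra $(A,\prec)$ is an algebra whose structure tensor lies in the closure of the $\GL(A)$-orbit of that of $A$. This relation is transitive and preserves polynomial identities. By the valuative criterion, the degenerations of $A$ are exactly the algebras $\Lambda/\eps\Lambda$, for $\prec$-stable lattices $\Lambda\subset A\otimes K$ of full rank (see \cite{GO88}). In any of them we put $uv=u\prec v+v\prec u$.

We claim that $R$ has a degeneration $A_s$ generated under $\prec$ by elements $x,y_1,\dots,y_s$ with $x^{l_s+1}=0$ and $y_i^2=0$. For $s=0$ take $R$ itself. Given $A_s$, there is a homomorphism $R_{l_s}\to A_s$ with $t\mapsto x$, because the identity $x^a\prec x^b=\frac b{a+b}x^{a+b}$ holds in $R$ and hence in $A_s$. Let $X,Y\in A_s\otimes K$ be the images of the elements of Lemma~\ref{lem:elliptic}. The words in $X,y_1,\dots,y_s,Y$ span a lattice of full rank, whose reduction is the required $A_{s+1}$.

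Now write $A_s=\Lambda/\eps\Lambda$ with $\Lambda\subset R\otimes K$, and lift the generators. By Nakayama's lemma their words span $\Lambda$; in particular one of the lifts has nonzero first derivative. At most $2^s(l_s+1)-1$ nonconstant monomials are nonzero in $A_s$, and Lemma~\ref{lem:lattice} concludes.
\end{proof}

\section{Large weights}\label{sec:large}

Fix $k$, and let $\md(m)$ be the least degree of a nonzero homogeneous element of $E_{k,m}(2)$, with $\md(0)=0$. This function is subadditive. So $\md(m)/m$ tends to its infimum $\sigma$, and $1/k\le\sigma\le1$. We first show that the lower bound gives the right order of magnitude.

\begin{lemma}\label{lem:count}
For every $k$ one has $\sigma k<15$.
\end{lemma}

\begin{proof}
We may assume $l=k-1\ge1$, and then $\sigma\le2/3$. Let $\psi(T)\sim T^l/l!^2$ be the number of tuples $(b_1,\dots,b_l)$ of non-negative integers with $\sum jb_j\le T$. Let $\cP$ be the space of polynomials of bidegree $(a,a)$ in $(x,y)\in R^2$, so that $\dim\cP\sim a^{2l}/l!^2$ as $a\to\infty$.

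The invariants in $\cP$ have weight at most $2a/\sigma$, and they are determined by their restrictions to $x=t$. A monomial $\prod_{j=0}^l(y^{(j+1)})^{b_j}$ of such a restriction has $\sum b_j=a$ and comes from weight $2a+\sum jb_j$. Hence
\[
\dim\cP^U\le\psi\big(2a(\sigma^{-1}-1)\big).
\]

The weights in $\cP$ are at least $2a$ and are symmetric about $(k+1)a$. So the part $\cP'$ of weight $\le(k+1)a$ has dimension at least $\frac12\dim\cP$. Choose a linear projection $\pi\colon\cP\to\cP^U$, and send $P\in\cP'$ to the map $\varphi\mapsto\pi(\varphi\cdot P)$ from $U$ to $\cP^U$. This assignment is injective, because the span of a nonzero orbit of a unipotent group contains a nonzero invariant. If $\varphi_j$ is given the weight $j-1$, the map is a polynomial of weight at most $(k+1)a-2a=la$. Therefore
\[
\tfrac12\dim\cP\le\psi(la)\,\dim\cP^U .
\]
Letting $a\to\infty$ gives $\big(2l(\sigma^{-1}-1)\big)^l\ge\frac12l!^2\ge(l/\mathrm e)^{2l}$. Thus $\sigma^{-1}\ge1+l/(2\mathrm e^2)>k/15$.
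\end{proof}

\begin{proposition}\label{prop:tail}
Let $\ell>\sigma k$ be an integer and let $r=\binom{\ell+1}2-1$. If $rc<n$, then $\Ez km$ is not nef for $m\gg0$.
\end{proposition}

\begin{proof}
Put $e_m=(\md(m)-\sigma m)/(\ell-\sigma k)$, which is $o(m)$, and let $\cT=\{\lambda:\tau_r(\lambda)>e_m\}$. We claim that $I_\cT(2)\ne E_{k,m}(2)$.

Suppose the contrary. On $R^2$, every polynomial map fixing the origin is the map $z_\alpha=x^\alpha$ $(1\le|\alpha|\le k)$ followed by a linear map. So there is a multihomogeneous invariant $Q$ in the $z_\alpha$, of some type $\lambda\in\cT$, whose pull-back is nonzero of degree $\md(m)$. Let $e$ be its total degree in the $z_\alpha$ with $|\alpha|\ge\ell$. There are at most $r$ other variables, and the multidegree of $Q$ is a weight of $\Sch\lambda$. Hence $e\ge\tau_r(\lambda)>e_m$.

Now substitute $z_\alpha=x^\alpha$ only for $|\alpha|<\ell$. The result is a nonzero invariant, of degree at most $\md(m)-\ell e$ in $x$ and of degree $e$ in the remaining $z_\alpha$. Expand it in monomials in the derivatives of these $z_\alpha$, and take a monomial which occurs and has maximal weight $w$. Then $e\le w\le ke$. The group $U$ changes a monomial only by terms of lower weight, so the coefficient of this one is a nonzero element of $E_{k,m-w}(2)$. Consequently
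\begin{equation}\label{eq:drop}
\md(m)\ge\ell e+\md(m-w)\ge\ell e+\sigma(m-ke).
\end{equation}
This says $e\le e_m$, a contradiction.

By Proposition~\ref{prop:dichotomy}(1), $\Ez km$ has a nonzero quotient $\Sch\lambda\OmZ$ with $\tau_r(\lambda)\le e_m$ and $|\lambda|\ge m/k$. Lemma~\ref{lem:vanishing} applies to it for $m\gg0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
By Lemma~\ref{lem:count} we may take $\ell=15$, so that $r=119$. For $k=3$ the invariant $A_1$ gives $\sigma\le3/5$, and we may take $\ell=2$, so that $r=2$.
\end{proof}

\section{Final remarks}\label{sec:remarks}

\begin{remark}[Dependence on the weight]
It was left open in \cite{Div26} whether ampleness really depends on the weight. It does: on a general threefold of large degree in $\PP^4$, the bundle $\Ez37$ is ample, while $\Ez36$, $\Ez38$ and $\Ez3{35}$ are not nef. By Theorem~\ref{thm:large}, the degree bound for order three in Theorem~\ref{thm:main}(2) necessarily tends to infinity with $m$.
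\end{remark}

\begin{remark}[Degrees]
The bounds $d_0$ are not explicit, because the constant $\kappa$ in \eqref{eq:model} is not. Our proof of ampleness uses the same exponent $q$ in all the equations, and we make no positive claim for arbitrary unequal degrees.
\end{remark}

\begin{remark}[Above the threshold]
Theorem~\ref{thm:criterion} and \eqref{eq:test} reduce each individual case to linear algebra, but we have no closed formula for $\rho(k,m)$ when $k\ge4$. The constant $120$ comes from a crude count and is unlikely to be sharp.

We do not know whether $\rho$ is bounded. We do know that, for each $k$, one has $\rho(k,m)\le119$ for infinitely many $m$. Indeed, $\md(m)-15m/k$ tends to $-\infty$, so it reaches a new strict minimum infinitely often. At such a weight the first inequality in \eqref{eq:drop} cannot hold with $\ell=15$ and $e\ge1$, and therefore $I_{120}(2)\ne E_{k,m}(2)$.
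\end{remark}

\end{document}
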